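\documentclass{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,tikz-cd}
\usepackage[hidelinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Assumption}{Assumption}

\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Df}{Def}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\Oh}{\widehat{\mathcal O}}
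\newcommand{\tri}[3]{\begin{pmatrix}#1&#2\\0&#3\end{pmatrix}}

\begin{document}

\title[Rigid algebras via gluing idempotents]{Rigid algebras with nonzero second Hochschild cohomology via gluing idempotents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, over every field, an associative algebra of dimension $11$ which is rigid although its second Hochschild cohomology is nonzero. In characteristic zero this settles a problem left open by Gerstenhaber and Schack. The algebra comes from a radical embedding: a gluing of two idempotents can be moved infinitesimally along the loops at the glued vertices, but no further. We also determine all versal deformation rings of finite dimensional associative algebras, and of Lie algebras, over an algebraically closed field of characteristic zero. Those of rigid algebras are exactly the Artinian local algebras defined over the algebraic numbers. Along the way we prove that the schemes of associative algebra structures satisfy Murphy's law.
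\end{abstract}

\subjclass[2020]{16S80, 16E40, 16G20, 14B12, 17B56}
\keywords{Hochschild cohomology; Idempotent gluing; Rigid algebra; Versal deformation}
\maketitle

\section{Introduction}

Let $k$ be a field and let $T$ be an associative $k$-algebra of finite dimension $d$. There are three classical ways to say that $T$ cannot be deformed. It is \emph{infinitesimally rigid} if $\HH^2(T)=0$. It is \emph{analytically rigid} if all its deformations over $k[[t]]$ are trivial. It is \emph{geometrically rigid} if, over the algebraic closure of $k$, its $\GL_d$-orbit is open in the scheme $\Alg_d$ of algebra structures. The first condition implies the other two \cite{Ger,Gab}, and in characteristic zero the last two are equivalent \cite{GS}. We call $T$ \emph{rigid} if it is both analytically and geometrically rigid.

Whether rigidity forces the second cohomology to vanish is one of the oldest questions of deformation theory. For complex Lie algebras, Richardson \cite{Ric} showed in 1967 that it does not; see \cite{CM} for further examples. For associative algebras, Gerstenhaber and Schack \cite{GS} found counterexamples in 1986. Their construction uses the Bockstein operator and needs positive characteristic. It leaves the following problem, which to our knowledge has remained open: \emph{over a field of characteristic zero, is there a rigid finite dimensional associative algebra $T$ with $\HH^2(T)\neq0$?}

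In geometric terms, one asks for a component of $\Alg_d$ which has a dense orbit and is nowhere reduced. Non-reduced components of $\Alg_d$ were studied by Dana-Picard and Schaps \cite{DS}, and we claim no novelty for their mere existence. For commutative algebras, Jelisiejew \cite{Jel} proved that Hilbert schemes of points satisfy Vakil's Murphy's law \cite{Vak} up to retraction. Statements of that kind allow extra parameters, so they do not produce rigid objects. Kaygun \cite{Kay} has recently given a criterion for an orbit to be open in terms of the quadratic obstruction.

Our first result solves the problem. Paths are composed from right to left.

\begin{theorema}[Theorem \ref{thm:small}]\label{A}
Let $k$ be any field and let $r\geq1$. Let $T_r$ be the algebra given by the quiver
\[
\begin{tikzcd}
& 3 \arrow[loop above, "{\ell_1,\dots,\ell_r}"] \arrow[dl,"\sigma"'] \arrow[dr,"\mu"] & \\
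1 \arrow[rr, shift left, "\beta"] & & 2 \arrow[ll, shift left, "{\alpha_1,\dots,\alpha_r}"]
\end{tikzcd}
\]
and the relations
\[
\alpha_i\beta=0,\qquad \ell_i\ell_j=0,\qquad \beta\sigma=0,\qquad \sigma\ell_i=0,\qquad \mu\ell_i=\beta\alpha_i\mu\qquad(1\le i,j\le r).
\]
Then $T_r$ is a rigid algebra of dimension $5r+6$ and $\dim\HH^2(T_r)=r$.
\end{theorema}

The construction starts from the work of Liu, Rubio y Degrassi and Wen \cite{LRW}. They compare $\HH^1(A)$ with $\HH^1(B)$ when $B\subset A$ is obtained by gluing two idempotents $e_1,e_n$ of a quiver algebra $A$. Loops at the glued vertices need special care in their comparison, which rests on the fact that in good characteristic no derivation sends such a loop to its vertex. We use this fact one cohomological degree higher. A loop at $e_1$ allows the gluing to move to first order. No derivation of $A$ undoes the motion, and the motion is obstructed because the loop is nilpotent. It remains to build an algebra whose deformations can move $B$ inside $A$ but cannot change $A$.

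To state the outcome, write $R_T$ for the \emph{deformation ring} of $T$, that is, the base ring of its miniversal deformation. Its tangent space is $\HH^2(T)$, and $T$ is rigid if $R_T$ is Artinian. Let $A(i)$ be the largest commutative quotient of $A/A(1-e_i)A$.

\begin{theorema}[Theorem \ref{thm:gluing}, Corollary \ref{cor:frozen}]\label{B}
Let $\mathrm{char}(k)=0$ and let $A$ be a quiver algebra whose relations have rational coefficients. Let $B$ be obtained from $A$ by gluing two vertices $e_1,e_n$ which are not joined by an arrow. Then $B$ is a diagonal corner of a rigid triangular matrix algebra $T$ with
\[
R_T\simeq A(1)\otimes A(n).
\]
In particular, $\dim\HH^2(T)$ is the total number of loops at $e_1$ and $e_n$.
\end{theorema}

To keep an arbitrary $A$ fixed we encode its relations by incidences of points and hyperplanes. This device goes back to von Staudt and underlies the theorem of Mn\"ev \cite{Mn}. It also realizes deformation spaces of positive dimension, with no extra parameters.

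\begin{theorema}[Theorem \ref{thm:universal}]\label{C}
Let $X$ be an affine scheme of finite type over $\Z$. There is a family $T(x)$ of algebras of some dimension $d$, parametrized by $X$, with the following properties.
\begin{enumerate}
\item The morphism $\GL_d\times X\to\Alg_d$, $(g,x)\mapsto g\cdot T(x)$, is smooth.
\item For every field $k$ and every $x\in X(k)$, the algebra $T(x)$ has global dimension at most $3$, satisfies $\HH^1(T(x))=0$, and has deformation ring $\Oh_{X_k,x}$.
\end{enumerate}
\end{theorema}

By (1), every singularity type of finite type over $\Z$ appears on some $\Alg_d$, which is Murphy's law. Finally, we obtain the complete list of deformation rings in characteristic zero.

\begin{theorema}[Theorem \ref{thm:list}]\label{D}
Let $k$ be algebraically closed of characteristic zero. The deformation rings of finite dimensional associative $k$-algebras are exactly the rings $\Oh_{X_k,x}$, where $X$ is of finite type over $\Q$ and $x\in X(k)$. Those of rigid algebras are exactly the Artinian local commutative $k$-algebras defined over $\overline{\Q}$. Both statements also hold for Lie algebras.
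\end{theorema}

We do not know whether $11$ is the smallest dimension of a rigid algebra with $\HH^2\neq0$.

\medskip
{\bf Outline.} Section \ref{sec:pre} collects what we need about gluing and deformation rings. In Section \ref{sec:gluing} we compute the deformations of a radical embedding. Section \ref{sec:small} contains the proof of Theorem \ref{A}. In Section \ref{sec:all} we finish the proof of Theorem \ref{B} and prove Theorems \ref{C} and \ref{D}. Section \ref{sec:ex} is devoted to examples, including a direct computation of $\HH^2(T_1)$.

\section{Preliminaries}\label{sec:pre}

\subsection{Quiver algebras and gluing}

Algebras are associative and unital unless they are called Lie algebras, and modules are left modules. We denote by $\Art$ the category of Artinian local commutative $k$-algebras $(R,\m)$ with residue field $k$, and by $k[\varepsilon]$ the dual numbers.

A \emph{quiver algebra} is an algebra $A=kQ/I$ with $Q$ a finite quiver and $I$ an admissible ideal. Let $e_1,\dots,e_n$ be its vertices. Let $\chi_i\colon A\to k$ be the homomorphism sending $e_i$ to $1$ and all other paths to $0$. For $n\geq2$, the subalgebra \emph{obtained by gluing $e_1$ and $e_n$} is
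\[
B=\{a\in A\mid \chi_1(a)=\chi_n(a)\}.
\]
It has codimension one and the same radical as $A$, so $B\subset A$ is a radical embedding; see \cite[\S2.4]{LRW}.

The algebra $A(i)$ of the introduction belongs to $\Art$, and its embedding dimension is the number of loops at $e_i$. For $R\in\Art$, a homomorphism $R\otimes A\to R$ of $R$-algebras which lifts $\chi_i$ kills $1-e_i$ and all commutators. Such homomorphisms therefore correspond to the elements of $\Hom(A(i),R)$.

\subsection{Deformation rings}

Let $R'\to R$ be a surjection of Artinian local commutative rings, and let $T$ be an $R$-algebra which is free of finite rank. A \emph{lifting} of $T$ is an $R'$-free $R'$-algebra $T'$ together with an isomorphism $R\otimes_{R'}T'\simeq T$. Isomorphisms of liftings are required to reduce to the identity. We use the same language for modules, for pairs consisting of an algebra and a module, and for Lie algebras.

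Now let $T$ be a $k$-algebra of dimension $d$. A \emph{deformation} of $T$ over $R\in\Art$ is a lifting along $R\to k$. Their isomorphism classes form a functor $\Df_T$, and $\Df_T(k[\varepsilon])=\HH^2(T)$. By \cite{Sch}, this functor has a hull. That is, there are a complete noetherian local $k$-algebra $R_T$, unique up to isomorphism, and a smooth transformation $\Hom(R_T,-)\to\Df_T$ which is bijective on $k[\varepsilon]$. We call $R_T$ the \emph{deformation ring} of $T$.

\begin{Lem}\label{lem:hull}
Let $S$ be a complete noetherian local $k$-algebra with residue field $k$. Let $\eta\colon\Hom(S,-)\to\Df_T$ be a natural transformation which is surjective for every $R\in\Art$.
\begin{enumerate}
\item If $S$ is Artinian, then so is $R_T$.
\item If the linear map $\eta_{k[\varepsilon]}$ is injective, then $R_T\simeq S$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $j\geq2$, the versal deformation over $R_T/\m^j$ is induced by a homomorphism $S\to R_T/\m^j$. This homomorphism is injective on tangent spaces, hence surjective. Thus $\dim_k R_T/\m^j\le\dim_k S/\m_S^j$ for all $j$, which proves (1). By smoothness of the hull, $\eta$ lifts to a homomorphism $R_T\to S$. In case (2) it is bijective on tangent spaces, hence surjective. The inequalities then show that it is an isomorphism.
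\end{proof}

Let $\Alg_d$ be the scheme over $\Z$ of associative multiplications on $\Z^d$ which have a unit \cite{Gab}. Choose a basis of $T$, and let $\Oh$ be the completed local ring of $(\Alg_d)_k$ at the resulting point. Since bases lift, the transformation $\Hom(\Oh,-)\to\Df_T$ is smooth. On tangent spaces it is the projection from Hochschild $2$-cocycles to $\HH^2(T)$. A versal ring is a power series ring over the miniversal one \cite{St}, so
\begin{equation}\label{eq:power}
\Oh\simeq R_T[[t_1,\dots,t_b]],\qquad b=d^2-\dim\Der(T).
\end{equation}
The tangent space of the quotient $k[[t_1,\dots,t_b]]$ is the space of $2$-coboundaries. The next lemma is well known, and we include the argument for completeness.

\begin{Lem}\label{lem:rigid}
If $R_T$ is Artinian, then $T$ is rigid. If $\mathrm{char}(k)=0$, the converse holds.
\end{Lem}

\begin{proof}
Choose a smooth locally closed subvariety $W\subset\GL_d$ through $1$ whose tangent space is a complement of $\Der(T)$. The orbit map $W\to(\Alg_d)_k$ is injective on tangent spaces at $1$, so $\Oh\to\Oh_{W,1}$ is surjective.

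Suppose that $R_T$ is Artinian. By \eqref{eq:power}, $\Oh_{\mathrm{red}}$ is a power series ring in $b=\dim W$ variables, so $\Oh_{\mathrm{red}}\simeq\Oh_{W,1}$. Every local homomorphism $\Oh\to k[[t]]$ therefore factors through $\Oh_{W,1}$. This says that every deformation over $k[[t]]$ has the form $g(t)\cdot T$ with $g(0)=1$. Moreover, over the algebraic closure, only one irreducible component passes through $T$, and it has dimension $b$. The orbit is locally closed of dimension at least $b$. It thus contains a neighbourhood of $T$, and is open by homogeneity.

In characteristic zero the orbit has dimension exactly $b$. If it is open, then \eqref{eq:power} shows that $R_T$ has Krull dimension zero.
\end{proof}

The definitions and results of this subsection hold verbatim for a finite dimensional Lie algebra $\g$, with $H^2(\g,\g)$ in place of $\HH^2(T)$ and the scheme of Lie brackets in place of $\Alg_d$.

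\subsection{Triangular matrix algebras}

A complete set of orthogonal idempotents lifts modulo a nilpotent ideal, and two lifts are conjugate by a unit congruent to $1$. The Peirce components of a lifting are free, being direct summands of a free module over a local ring. Their ranks are those of the original components. This gives the following lemma.

\begin{Lem}\label{lem:tri}
Let $M$ be a $C$-$B$-bimodule. Every lifting of $T=\tri CMB$ has the form $\tri{C'}{M'}{B'}$, where $(C',M',B')$ is a lifting of the triple $(C,M,B)$. Two liftings of $T$ are isomorphic if and only if the corresponding triples are. \qed
\end{Lem}

\section{Deformations of radical embeddings}\label{sec:gluing}

Throughout this section $A$ is a quiver algebra and $B\subset A$ is obtained by gluing $e_1$ and $e_n$. We suppose that there is no arrow between $e_1$ and $e_n$ in either direction. For $R\in\Art$, an \emph{embedded deformation} of $B$ is an $R$-subalgebra $B'\subset R\otimes A$ which is a direct summand as an $R$-module and reduces to $B$. We first show that every embedded deformation is again a gluing.

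\begin{Prop}\label{prop:embedded}
The embedded deformations of $B$ over $R$ are the subalgebras
\[
B'=\{a\in R\otimes A\mid\varphi_1(a)=\varphi_n(a)\},
\]
where $\varphi_1,\varphi_n\colon R\otimes A\to R$ are $R$-algebra homomorphisms lifting $\chi_1,\chi_n$. The pair $(\varphi_1,\varphi_n)$ is determined by $B'$. Hence the functor of embedded deformations is represented by $A(1)\otimes A(n)$.
\end{Prop}

\begin{proof}
Given $\varphi_1$ and $\varphi_n$, the linear form $\lambda=\varphi_1-\varphi_n$ satisfies $\lambda(e_1)=1$. Its kernel is therefore an embedded deformation. The kernel determines $\lambda$, and $\lambda$ determines the pair because $\varphi_1(a)=\lambda(ae_1)$.

Conversely, let $B'$ be an embedded deformation. Then $R\otimes A=B'\oplus Re_1$. Let $\lambda$ be the linear form with kernel $B'$ and $\lambda(e_1)=1$. It reduces to $\chi_1-\chi_n$. Let $R\otimes A$ act on its $R$-dual by $(a\cdot f)(c)=f(ca)$, and let $V$ be the submodule generated by $\lambda$. For $a\in B'$, the form $a\cdot\lambda$ vanishes on $B'$, so it is a multiple of $\lambda$. Therefore
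\[
V=R\lambda+R(e_1\cdot\lambda).
\]
The two generators reduce to the independent forms $\chi_1-\chi_n$ and $\chi_1$. Hence $V$ is free of rank two and $V/\m V=k\chi_1\oplus k\chi_n$. It follows that $V=e_1V\oplus e_nV$, with both summands free of rank one.

Since no arrow joins $e_1$ and $e_n$, both summands are submodules. For $i=1,n$, let $\varphi_i$ be the homomorphism by which $R\otimes A$ acts on $e_iV$. It lifts $\chi_i$. Any $f\in e_iV$ satisfies $f(a)=(a\cdot f)(1)=\varphi_i(a)f(1)$, so it is a multiple of $\varphi_i$. Thus $\lambda$ is a linear combination of $\varphi_1$ and $\varphi_n$. The conditions $\lambda(e_1)=1$ and $\lambda(1)=0$ give $\lambda=\varphi_1-\varphi_n$.
\end{proof}

The following notion lets us turn embedded deformations into deformations of a single algebra.

\begin{Def}
Let $C$ be a finite dimensional algebra and $M$ a finite dimensional $C$-module. The pair $(C,M)$ is \emph{frozen} if each of its deformations over each $R\in\Art$ is isomorphic to $(R\otimes C,R\otimes M)$.
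\end{Def}

We do not require $C$ itself to be rigid. The next condition plays the role of Assumption 1 of \cite{LRW}.

\begin{Assumption}\label{ass}
Every derivation $\partial$ of $A$ satisfies $\chi_1\partial=\chi_n\partial=0$.
\end{Assumption}

It holds in characteristic zero. Indeed, $\chi_i\partial$ always vanishes on idempotents, and if $a^j=0$, then $0=\chi_i\partial^j(a^j)=j!\,(\chi_i\partial a)^j$.

\begin{Thm}\label{thm:gluing}
Let $(C,M)$ be a frozen pair with $\End_C(M)^{\mathrm{op}}=A$, and put $T=\tri CMB$.
\begin{enumerate}
\item Every deformation of $T$ over $R\in\Art$ is isomorphic to $\tri{R\otimes C}{R\otimes M}{B'}$ for an embedded deformation $B'$ of $B$.
\item The algebra $T$ is rigid.
\item If Assumption \ref{ass} holds, then $R_T\simeq A(1)\otimes A(n)$. In particular, $\dim\HH^2(T)$ is the total number of loops at $e_1$ and $e_n$.
\end{enumerate}
\end{Thm}

\begin{proof}
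(1) By Lemma \ref{lem:tri}, and since the pair is frozen, a deformation of $T$ is given by a triple $(R\otimes C,R\otimes M,B')$. The right action of $B'$ is a homomorphism
\[
B'\longrightarrow\End_{R\otimes C}(R\otimes M)^{\mathrm{op}}=R\otimes A
\]
which lifts the inclusion of $B$. It is a split injection of $R$-modules, so it identifies $B'$ with an embedded deformation.

(2) By (1) and Proposition \ref{prop:embedded}, we have a surjective natural transformation
\[
\eta\colon\Hom(A(1)\otimes A(n),-)\longrightarrow\Df_T.
\]
Apply Lemma \ref{lem:hull}(1) and Lemma \ref{lem:rigid}.

(3) Let $B'$ be an embedded deformation over $k[\varepsilon]$ which gives the trivial deformation of $T$. By Lemma \ref{lem:tri}, its triple is isomorphic to the trivial one. The isomorphism includes a bijection $\psi$ of $k[\varepsilon]\otimes M$, congruent to the identity and semilinear for an automorphism of $k[\varepsilon]\otimes C$. Conjugation by $\psi$ is an automorphism $1+\varepsilon\partial$ of $k[\varepsilon]\otimes A$, with $\partial\in\Der(A)$, and it maps $B'$ onto $k[\varepsilon]\otimes B$. So $B'$ corresponds to the pair $(\chi_1+\varepsilon\chi_1\partial,\ \chi_n+\varepsilon\chi_n\partial)$. By Assumption \ref{ass}, this is the trivial pair. Hence $\eta_{k[\varepsilon]}$ is injective, and Lemma \ref{lem:hull}(2) applies.
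\end{proof}

\section{Rigid algebras with three simple modules}\label{sec:small}

To apply Theorem \ref{thm:gluing} we need a frozen pair whose endomorphism algebra has a loop. Fix $r\geq1$. Let $C$ be the quiver algebra with vertices $1,2$, arrows $\beta\colon1\to2$ and $\alpha_1,\dots,\alpha_r\colon2\to1$, and relations $\alpha_i\beta=0$. For $r=1$ this is the Auslander algebra of the dual numbers. Let
\[
M=Ce_2\oplus S_1,
\]
where $S_1$ is the simple module at $1$. Write $\mu$ for the generator $e_2$ of the first summand and $\sigma$ for a generator of the second. We have the bases
\begin{equation}\label{eq:bases}
C:\ e_1,\ e_2,\ \beta,\ \alpha_i,\ \beta\alpha_i;\qquad e_1M:\ \sigma,\ \alpha_i\mu;\qquad e_2M:\ \mu,\ \beta\alpha_i\mu .
\end{equation}

\begin{Lem}\label{lem:frozen}
The pair $(C,M)$ is frozen.
\end{Lem}

\begin{proof}
Let $(C',M')$ be a deformation over $R$. Lift $e_1,e_2$ to complementary idempotents, and lift $\alpha_i,\beta,\mu,\sigma$ to the corresponding Peirce components. By Nakayama's lemma, the elements \eqref{eq:bases} are bases over $R$. Hence
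\[
\alpha_i\beta=\tau_ie_1,\qquad\beta\sigma=u\mu+\sum_iv_i\,\beta\alpha_i\mu
\]
for some $\tau_i,u,v_i\in\m$. After replacing $\sigma$ by $\sigma-\sum_iv_i\alpha_i\mu$, we have $\beta\sigma=u\mu$. Then
\[
\tau_i\sigma=\alpha_i\beta\sigma=u\,\alpha_i\mu .
\]
As $\sigma$ and $\alpha_i\mu$ belong to a basis, $\tau_i=u=0$. So $C'$ and $M'$ have the same structure constants as $C$ and $M$.
\end{proof}

The top and the socle of $Ce_2$ are concentrated at the vertex $2$. There are thus no nonzero maps between the two summands of $M$, and
\[
A=\End_C(M)^{\mathrm{op}}=e_2Ce_2\times k,\qquad e_2Ce_2\simeq k[x_1,\dots,x_r]/(x_1,\dots,x_r)^2.
\]
Let $B\subset A$ be obtained by gluing the two vertices of $A$. Abstractly $B$ is just $e_2Ce_2$, and it is the embedding that matters. Denote the unit of $B$ by $e_3$ and put $\ell_i=(\beta\alpha_i,0)$. Then $\mu\ell_i=\beta\alpha_i\mu$ and $\sigma\ell_i=0$. Hence the algebra $T_r$ of Theorem \ref{A} maps onto $\tri CMB$. The relations of $T_r$ show that it is spanned by the elements \eqref{eq:bases} together with $e_3,\ell_1,\dots,\ell_r$. The map is therefore an isomorphism.

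\begin{Thm}\label{thm:small}
Over every field, $T_r$ is a rigid algebra of dimension $5r+6$ with
\[
R_{T_r}\simeq k[x_1,\dots,x_r]/(x_1,\dots,x_r)^2.
\]
In particular, $\dim\HH^2(T_r)=r$.
\end{Thm}

\begin{proof}
The dimension is $(2r+3)+(2r+2)+(r+1)$. Rigidity follows from Lemma \ref{lem:frozen} and Theorem \ref{thm:gluing}(2). In characteristic zero the rest is Theorem \ref{thm:gluing}(3).

Assumption \ref{ass} fails when $r=1$ and $\mathrm{char}(k)=2$, so we check directly, in all characteristics, that $\eta_{k[\varepsilon]}$ is injective. To a deformation $(C',M',B')$ of the triple attach the linear form
\[
B'\longrightarrow R,\qquad a\longmapsto\mathrm{tr}(a\mid e_1M')-\mathrm{tr}(a\mid e_2M').
\]
It does not depend on the lifts of $e_1$ and $e_2$, since any two choices are conjugate. It vanishes for the trivial deformation, because $B$ is local and $\dim e_1M=\dim e_2M$. In the embedded deformation with parameters $x_1,\dots,x_r\in\m$, the algebra $B'$ contains the element $(\beta\alpha_i,x_i)$. This element acts by $x_i$ on $\sigma$, sends $\mu$ to $\beta\alpha_i\mu$, and kills the other basis vectors of $M'$. The form takes the value $x_i$ on it. So the deformation is trivial only if all $x_i$ vanish, and Lemma \ref{lem:hull}(2) applies.
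\end{proof}

\begin{Cor}
Over every field and in every dimension $d\geq11$, there is a rigid algebra with nonzero second Hochschild cohomology.
\end{Cor}

\begin{proof}
By Lemma \ref{lem:tri} with $M=0$, the algebra $T_1\times k^{d-11}$ has the same deformation functor as $T_1$.
\end{proof}

\section{Arbitrary deformation rings}\label{sec:all}

\subsection{Encoding a ring by incidences}

Let $\Lambda$ be a finitely presented ring, not necessarily commutative. We embed its modules into those of an algebra which has no deformations. Related embeddings are constructed in \cite{NRS}. Here it is essential that the target is a monomial algebra on a tree.

Write each relation of $\Lambda$ as an equality of two nonzero polynomials with nonnegative coefficients. Introduce a generator for every intermediate result in their evaluation, and make copies of generators where needed. We obtain a presentation with generators $x_1,\dots,x_m$ and relations of the three types
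\[
x_s=x_t,\qquad x_a+x_b=x_c,\qquad x_ax_b=x_c.
\]
Here $x_0$ stands for $1$, we have $0\le s<t\le m$, and $a,b,c$ are distinct and positive.

Let $u_0,\dots,u_m$ be the standard columns in $\Lambda^{m+1}$ and $u_0^*,\dots,u_m^*$ the standard rows. We consider the following indexed families of columns, called \emph{points}, and of rows, called \emph{hyperplanes}.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
\text{points}&\text{hyperplanes}&\text{indexed by}\\ \hline
\mathbf 1=\sum_su_s,\quad v=u_0+\sum_{a\geq1}x_au_a&&\\
u_s&u_s^*&0\le s\le m\\
u_s+u_t&u_s^*-u_t^*&0\le s<t\le m\\
&h_a=x_au_0^*-u_a^*&1\le a\le m\\
&u_a^*+u_b^*-u_c^*&\text{relations }x_a+x_b=x_c\\
v_{abc}=u_0+u_b+x_au_a+x_au_c&h_{abc}=x_au_b^*-u_c^*&\text{relations }x_ax_b=x_c
\end{array}
\]
The \emph{pivot} of a point is its first displayed coordinate, and the pivot of a hyperplane is its last one. Every pivot is $\pm1$. A point $p$ and a hyperplane $h$ are \emph{incident} if $hp=0$ in $\Lambda$.

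Let $Q$ be the star-shaped quiver with a central vertex $o$, an arrow $p\to o$ for each point, and an arrow $o\to h$ for each hyperplane. Let $C$ be the quotient of $\Z Q$ by the paths $p\to o\to h$ with $p$ and $h$ incident. In this subsection, tensor products with $C$ and $\Lambda$ are taken over $\Z$.

For a commutative ring $R$ and an $R\otimes\Lambda$-module $N$, define an $R\otimes C$-module $F(N)$ as follows. Place $N^{m+1}$ at $o$ and $N$ at all other vertices, and let each arrow act by its column or row.

\begin{Prop}\label{prop:encode}
The functor $F$ is fully faithful. Let $R'\to R$ be a surjection of Artinian local commutative rings, and let $N$ be an $R\otimes\Lambda$-module which is free of finite rank over $R$.
\begin{enumerate}
\item Every lifting of the pair $(R\otimes C,F(N))$ is isomorphic to $(R'\otimes C,F(N'))$ for a lifting $N'$ of $N$.
\item Every automorphism of $R'\otimes C$ which reduces to the identity is conjugation by a unit which reduces to $1$. Consequently, the lifting $N'$ in $(1)$ is unique up to isomorphism.
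\end{enumerate}
\end{Prop}

\begin{proof}
Let $f\colon F(N)\to F(N_1)$ be a homomorphism. The arrows from the points $u_s$ show that $f_o$ is diagonal. The arrow from $\mathbf 1$ shows that all its diagonal entries equal $f_{\mathbf 1}$. The pivots then show that all other components of $f$ equal $f_{\mathbf 1}$, and the arrow from $v$ shows that $f_{\mathbf 1}$ is $\Lambda$-linear. So $F$ is fully faithful.

(1) Let $(C',M')$ be a lifting. Lift the vertices and the arrows to $C'$. If $p$ and $h$ are incident, then $e_hCe_p=0$, so $e_hC'e_p=0$. The lifted arrows thus satisfy the relations of $C$, and we obtain an isomorphism $R'\otimes C\simeq C'$.

A map between free $R'$-modules of finite rank is invertible as soon as its reduction is. So the arrows from the points $u_s$ identify $M'_o$ with $\bigoplus_sM'_{u_s}$, and the arrow from $\mathbf 1$ identifies each summand with $N':=M'_{\mathbf 1}$. At each remaining vertex, identify the component of $M'$ with $N'$ so that the pivot keeps its value $\pm1$. Now all arrows are columns and rows with entries in $\End_{R'}(N')$, and those of $u_s$ and $\mathbf 1$ are as in the table. We determine the others in turn.
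\begin{itemize}
\item[(a)] A coordinate which is absent from a hyperplane in the table is zero, by incidence with the corresponding $u_s$. So the rows $u_s^*$ are as in the table. Incidence with them shows that the coordinates absent from a point are zero too.
\item[(b)] The rows $u_s^*-u_t^*$ are as in the table, by incidence with $\mathbf 1$. So are the columns $u_s+u_t$, by incidence with $u_s^*-u_t^*$. So are the rows $u_a^*+u_b^*-u_c^*$, by incidence with $u_a+u_c$ and $u_b+u_c$.
\item[(c)] The column of $v$ is $u_0+\sum_aX_au_a$ for certain operators $X_a$ lifting the action of $x_a$. By incidence with $v$, the row of $h_a$ is $X_au_0^*-u_a^*$.
\item[(d)] By incidence with $u_0^*-u_b^*$, $h_a$ and $\pm(u_a^*-u_c^*)$, the column of $v_{abc}$ is $u_0+u_b+X_au_a+X_au_c$. By incidence with $v_{abc}$, the row of $h_{abc}$ is $X_au_b^*-u_c^*$.
\end{itemize}
Each defining relation of $\Lambda$ says that $v$ is incident with one of $u_s^*-u_t^*$, $u_a^*+u_b^*-u_c^*$ and $h_{abc}$. Hence the $X_a$ satisfy these relations. They make $N'$ a lifting of $N$, and $M'=F(N')$.

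(2) After a conjugation we may suppose that the automorphism fixes the vertices. Each arrow spans its Peirce component, so it is multiplied by a scalar which reduces to $1$. As $Q$ is a tree, this rescaling is conjugation by a linear combination of vertices which reduces to $1$. An isomorphism between two lifted pairs can therefore be adjusted to be the identity on $R'\otimes C$. It then comes from an isomorphism of $R'\otimes\Lambda$-modules, because $F$ is fully faithful.
\end{proof}

Together with Theorem \ref{thm:gluing}, the following consequence proves Theorem \ref{B}.

\begin{Cor}\label{cor:frozen}
Let $A$ be a quiver algebra whose relations have coefficients in the prime field. Then there is a frozen pair whose module has endomorphism algebra $A^{\mathrm{op}}$.
\end{Cor}

\begin{proof}
We have $A=k\otimes\Lambda$ for a finitely presented ring $\Lambda$. Every lifting of the free module $A$ to $R\otimes A$ is trivial, as one sees by lifting its generator. By Proposition \ref{prop:encode}, the pair $(k\otimes C,F(A))$ is as required.
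\end{proof}

\subsection{Associative algebras}

Now let $\Lambda$ be commutative and put $X=\Spec\Lambda$. A point $x\in X(R)$ makes $R$ into a $\Lambda$-module $R_x$. We form the one-point extension
\[
T(x)=\tri{R\otimes C}{F(R_x)}{R},
\]
and call its new vertex $\omega$. It is free over $R$ of a rank $d$ which does not depend on $x$. With its obvious basis it defines a morphism $X\to\Alg_d$.

\begin{Thm}\label{thm:universal}
The morphism $\GL_d\times X\to\Alg_d$, $(g,x)\mapsto g\cdot T(x)$, is smooth. If $k$ is a field and $x\in X(k)$, then $T(x)$ has global dimension at most $3$, $\HH^1(T(x))=0$, and $\Df_{T(x)}$ is pro-represented by $\Oh_{X_k,x}$.
\end{Thm}

\begin{proof}
Both schemes are of finite type over $\Z$, so smoothness can be tested on surjections $R'\to R$ of Artinian local rings. Let $T'\in\Alg_d(R')$ reduce to $g\cdot T(x)$, with $(g,x)\in\GL_d(R)\times X(R)$. By means of $g$, the algebra $T'$ is a lifting of $T(x)$. By Lemma \ref{lem:tri}, liftings of $T(x)$ are the same as liftings of the pair $(R\otimes C,F(R_x))$. Up to isomorphism, the liftings of the module $R_x$ correspond bijectively to the points $x'\in X(R')$ above $x$. So Proposition \ref{prop:encode}(1) gives such a point and an isomorphism $g'\colon T(x')\to T'$ lifting $g$. This proves smoothness.

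For $R=k$, Proposition \ref{prop:encode}(2) shows that $x'$ is determined by $T'$. Hence $\Df_{T(x)}\simeq\Hom(\Oh_{X_k,x},-)$.

Let $\partial$ be a derivation of $T(x)$. Up to conjugation by a unit congruent to $1$, the automorphism $1+\varepsilon\partial$ fixes $e_\omega$ and, by Proposition \ref{prop:encode}(2), is the identity on $k[\varepsilon]\otimes C$. As $F$ is fully faithful, it then acts on the upper right corner by a scalar $1+c\varepsilon$. This is conjugation by $1-c\varepsilon e_\omega$, so $\partial$ is inner.

Finally, the vertices of $T(x)$ lie in four successive layers: $\omega$, the points, $o$, and the hyperplanes. Its quiver thus has no path of length $4$, and its global dimension is at most $3$.
\end{proof}

\begin{Rem}
The bound $3$ is optimal. A quiver algebra $T$ of global dimension at most $2$ has $\HH^3(T)=0$ by \cite{Hap}. Its deformations are therefore unobstructed, and $R_T$ is a power series ring.
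\end{Rem}

\subsection{Lie algebras}

We pass to Lie algebras by reducing to the deformations which are invariant under a torus, in the spirit of Carles \cite{Car}.

\begin{Prop}\label{prop:lie}
Let $\mathrm{char}(k)=0$, let $x\in X(k)$ and put $T=T(x)$. Then the solvable Lie algebra $\g=T/k1$, with the commutator bracket, has deformation ring $\Oh_{X_k,x}$.
\end{Prop}

\begin{proof}
The rule $T'\mapsto T'/R1$ defines a natural map $\Df_T\to\Df_\g$. By Theorem \ref{thm:universal} and Lemma \ref{lem:hull}(2), it suffices to show that this map is surjective, and injective on $k[\varepsilon]$.

Write $T_{ts}=e_tTe_s$. Attach to the vertices $s$ distinct powers $w_s$ of $10$, and put $z=\sum_sw_se_s$. Then $\mathrm{ad}\,z$ acts on $T_{ts}$ by $w_t-w_s$. Let $\g'$ be a deformation of $\g$ over $R$, and lift $z$ to $z'\in\g'$. The generalized eigenspaces of the $k$-linear derivation $\mathrm{ad}\,z'$ give a decomposition into free $R$-modules
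\[
\g'=\mathfrak t\oplus\bigoplus_{s\neq t}\g_{ts},
\]
where $\mathfrak t$ belongs to the eigenvalue $0$ and $\g_{ts}$ lifts $T_{ts}$. The bracket adds eigenvalues. By the choice of the $w_s$, we have $[\g_{ut},\g_{ts}]\subset\g_{us}$, and $[\g_{qu},\g_{ts}]=0$ unless $u=t$ or $q=s$.

Every nonzero $\g_{ts}$ other than $\g_{o\omega}$ has rank one, so $\mathfrak t$ acts on it by a linear form $\lambda_{ts}$. The module $\g_{o\omega}$ is the direct sum of the $\mathfrak t$-stable lines $[\g_{op},\g_{p\omega}]$ for $p=u_0,\dots,u_m$. The line for $p=\mathbf 1$ is also stable, and the coordinates of its generator are all units. So $\mathfrak t$ acts on $\g_{o\omega}$ by a single linear form $\lambda_{o\omega}$.

If $T_{ut}T_{ts}\neq0$, then $[\g_{ut},\g_{ts}]$ contains a vector which is nonzero modulo $\m$, and hence $\lambda_{us}=\lambda_{ut}+\lambda_{ts}$. This applies to the triples $(s,t,u)=(\omega,p,o)$ and $(\omega,o,h)$, and to $(p,o,h)$ whenever $T_{hp}\neq0$. Putting $\lambda_t=\lambda_{t\omega}$ and $\lambda_\omega=0$, we obtain $\lambda_{ts}=\lambda_t-\lambda_s$ whenever $\g_{ts}\neq0$. The forms $\lambda_t$ with $t\neq\omega$ are a basis of the dual of $\mathfrak t$, since this is so modulo $\m$. They vanish on $[\mathfrak t,\mathfrak t]$, so $\mathfrak t$ is abelian.

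Let $T'=\bigoplus_sRe_s\oplus\bigoplus_{s\neq t}\g_{ts}$, with $e_tT'e_s=\g_{ts}$ for $s\neq t$. Define the product $\g_{ut}\times\g_{ts}\to\g_{us}$ to be the bracket. Take nonzero $a\in\g_{qu}$, $b\in\g_{ut}$ and $c\in\g_{ts}$. The quiver of $T$ has no oriented cycle, so $q\neq s$ and $[a,c]=0$. The Jacobi identity now reads $[[a,b],c]=[a,[b,c]]$. Thus $T'$ is a deformation of $T$, and $T'/R1\simeq\g'$.

Finally, let $R=k[\varepsilon]$. Two lifts of $z$ differ by $\varepsilon(z_0+[y,z])$, where $y\in\g$ and $z_0$ is a combination of vertices. Up to the automorphism $1+\varepsilon\,\mathrm{ad}\,y$, they differ by $\varepsilon z_0\in\mathfrak t$ and give the same decomposition. So the class of $T'$ depends only on that of $\g'$. The resulting map is a left inverse of $\Df_T(k[\varepsilon])\to\Df_\g(k[\varepsilon])$, as one sees by forming $z'$ from lifted idempotents.
\end{proof}

\subsection{The list of deformation rings}

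\begin{Thm}\label{thm:list}
Let $k$ be algebraically closed of characteristic zero. For a complete noetherian local $k$-algebra $S$ with residue field $k$, the following are equivalent.
\begin{enumerate}
\item $S$ is the deformation ring of a finite dimensional associative algebra.
\item $S$ is the deformation ring of a finite dimensional Lie algebra.
\item $S\simeq\Oh_{X_k,x}$ for a scheme $X$ of finite type over $\Q$ and a point $x\in X(k)$.
\end{enumerate}
Moreover, $S$ is the deformation ring of a rigid associative algebra, or of a rigid Lie algebra, if and only if $S\simeq k\otimes_{\overline\Q}S_0$ for a finite dimensional local commutative $\overline\Q$-algebra $S_0$.
\end{Thm}

\begin{proof}
In (3) we may take $X$ affine and choose a model of finite type over $\Z$. Then (1) and (2) follow from Theorem \ref{thm:universal} and Proposition \ref{prop:lie}.

Suppose that $S=R_T$. The orbit $O$ of $T$ is smooth of dimension $b$, and its tangent space at each point is the space of $2$-coboundaries. Choose structure constants $y=(y_1,\dots,y_b)$ such that $y\colon O\to\mathbb A^b_k$ is \'etale on a nonempty open subset. The image of this subset is open, so it contains a point $c\in\Q^b$. After a change of basis of $T$, we may suppose that $y(T)=c$ and that $y|_O$ is \'etale at $T$. Then the $y_i-c_i$ can be taken as the variables $t_i$ in \eqref{eq:power}. Hence $R_T$ is the completed local ring of $X_k$ at $T$, where $X\subset(\Alg_d)_\Q$ is defined by $y=c$. This proves that (1) implies (3). The same argument shows that (2) implies (3).

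By Lemma \ref{lem:rigid}, the deformation rings of rigid algebras are the Artinian rings in (3). If $\Oh_{X_k,x}$ is Artinian, then $x$ is an isolated point, so it comes from an isolated point of $X_{\overline\Q}$. Conversely, $S_0$ descends to a local algebra $S_1$ over a number field $K\subset k$. If $X=\Spec S_1$ is viewed as a scheme over $\Q$, then $k\otimes_KS_1$ is one of the local rings of $X_k$.
\end{proof}

\section{Examples}\label{sec:ex}

The first example recomputes $\HH^2(T_1)$ by parallel paths, independently of Section \ref{sec:gluing}.

\begin{Ex}
Put $\alpha=\alpha_1$ and $\ell=\ell_1$. A first order deformation of $T_1$ perturbs each relation by the basis paths parallel to it:
\begin{gather*}
\alpha\beta=\varepsilon\tau e_1,\qquad
\ell^2=\varepsilon(ae_3+b\ell),\qquad
\beta\sigma=\varepsilon(u\mu+v\beta\alpha\mu),\\
\sigma\ell=\varepsilon(x\sigma+y\alpha\mu),\qquad
\mu\ell=\beta\alpha\mu+\varepsilon(p\mu+q\beta\alpha\mu).
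\end{gather*}
The overlap $\alpha\beta\sigma$ gives $\tau=u=0$, and $\beta\sigma\ell$ then gives $y=0$. The overlap $\mu\ell^2$ gives $a=0$ and $b=2p$. The overlaps $\sigma\ell^2$ and $\ell^3$ give nothing more. So the cocycles have the four free parameters $v,x,p,q$.

The coboundaries span three directions. Rescaling arrows changes $q$. Adding a multiple of $\alpha\mu$ to $\sigma$ changes $v$. Adding a multiple of $e_3$ to $\ell$ changes $x$ and $p$ by the same amount. The remaining substitution, adding a multiple of $\beta\alpha\mu$ to $\mu$, changes nothing.

Hence $\HH^2(T_1)$ is spanned by the class of the deformation $\sigma\ell=\varepsilon\sigma$. The obstruction is visible on the overlap $\sigma\ell^2$: the relations $\sigma\ell=t\sigma$ and $\ell^2=0$ force $t^2=0$.
\end{Ex}

The next example explains why the glued vertices must not be joined by an arrow.

\begin{Ex}
Let $A$ be the path algebra of $1\xrightarrow{\gamma}2$. The pair $(A,A)$ is frozen, and gluing the two vertices gives $B=k1\oplus k\gamma$. The subalgebras $B_t=k1\oplus k(\gamma+te_1)$ are semisimple for $t\neq0$. So $\tri AAB$ deforms to an algebra with more simple modules, and it is not rigid.
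\end{Ex}

The first obstruction can occur at any order, also in mixed characteristic.

\begin{Ex}
Take $\Lambda=\Z[x]/(x^j)$ with $j\geq2$ in Theorem \ref{thm:universal}. Over every field we obtain a rigid algebra of global dimension $3$ with $\HH^1=0$ and $\HH^2\simeq k$. Its nontrivial first order deformations extend to $k[t]/(t^j)$, but not to $k[t]/(t^{j+1})$. For $\Lambda=\Z/p^j$ we obtain an $\mathbb F_p$-algebra with $\HH^1=\HH^2=0$ which lifts to $\Z/p^j$, but not to $\Z/p^{j+1}$.
\end{Ex}

Finally, the arithmetic condition in Theorem \ref{thm:list} is a real restriction.

\begin{Ex}
Let $c\in\mathbb C\setminus\{0,1\}$ and let
\[
S_c=\mathbb C[x,y]\big/\big((x,y)^5+(xy(x-y)(x-cy))\big).
\]
The associated graded algebra of $S_c$ determines the binary quartic up to linear substitution and scaling, and hence the six cross-ratios of its roots. So $S_c$ is defined over $\overline\Q$ if and only if $c$ is algebraic. In that case $S_c$ is the deformation ring of a rigid complex algebra. If $c$ is transcendental, then $S_c$ is not the deformation ring of any finite dimensional complex associative algebra or Lie algebra.
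\end{Ex}

\begin{thebibliography}{99}

\bibitem{Car} R. Carles, Sur la structure des alg\`ebres de Lie rigides. \emph{Ann. Inst. Fourier} 34 (1984), 65--82.

\bibitem{CM} R. Carles and M. C. M\'arquez, Different methods for the study of obstructions in the schemes of Jacobi. \emph{Ann. Inst. Fourier} 61 (2011), 453--490.

\bibitem{DS} T. Dana-Picard and M. Schaps, Non-reduced components of $\mathrm{Alg}_n$. In: \emph{Algebras and Modules II}, CMS Conf. Proc. 24, Amer. Math. Soc., 1998.

\bibitem{Gab} P. Gabriel, Finite representation type is open. In: \emph{Representations of Algebras}, Lecture Notes in Math. 488, Springer, 1975, 132--155.

\bibitem{Ger} M. Gerstenhaber, On the deformation of rings and algebras. \emph{Ann. of Math.} 79 (1964), 59--103.

\bibitem{GS} M. Gerstenhaber and S. D. Schack, Relative Hochschild cohomology, rigid algebras, and the Bockstein. \emph{J. Pure Appl. Algebra} 43 (1986), 53--74.

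\bibitem{Hap} D. Happel, Hochschild cohomology of finite-dimensional algebras. In: Lecture Notes in Math. 1404, Springer, 1989, 108--126.

\bibitem{Jel} J. Jelisiejew, Pathologies on the Hilbert scheme of points. \emph{Invent. Math.} 220 (2020), 581--610.

\bibitem{Kay} A. Kaygun, Geometric rigidity in moduli stacks of algebras. arXiv:2601.05715.

\bibitem{LRW} Y. Liu, L. Rubio y Degrassi and C. Wen, On the first Hochschild cohomology of finite dimensional quiver algebras under gluing idempotents. arXiv preprint, 2022.

\bibitem{Mn} N. E. Mn\"ev, The universality theorems on the classification problem of configuration varieties and convex polytopes varieties. In: Lecture Notes in Math. 1346, Springer, 1988, 527--543.

\bibitem{NRS} A. Neeman, A. Ranicki and A. Schofield, Representations of algebras as universal localizations. \emph{Math. Proc. Cambridge Philos. Soc.} 136 (2004), 105--117.

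\bibitem{Ric} R. W. Richardson, On the rigidity of semi-direct products of Lie algebras. \emph{Pacific J. Math.} 22 (1967), 339--344.

\bibitem{Sch} M. Schlessinger, Functors of Artin rings. \emph{Trans. Amer. Math. Soc.} 130 (1968), 208--222.

\bibitem{St} The Stacks Project, chapter \emph{Formal Deformation Theory}, section \emph{Minimal versal formal objects}.

\bibitem{Vak} R. Vakil, Murphy's law in algebraic geometry: badly-behaved deformation spaces. \emph{Invent. Math.} 164 (2006), 569--590.

\end{thebibliography}

\end{document}
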